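\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Szemer\'edi's theorem, uniformly in the length]{Szemer\'edi's theorem in the integers and the primes, uniformly in the length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gowers showed in 2001 that a subset of $\{1,\dots,N\}$ of fixed positive density contains a $k$-term arithmetic progression once $N$ exceeds a five-fold exponential in $k$. Later bounds are far stronger for fixed $k$, but leave the dependence on $k$ unspecified. We prove that three exponentials suffice: at density $\delta$ it is enough that $N\geq\exp\exp(C^k\log^2(2/\delta))$, with $C$ absolute. For subsets of the primes of relative density $\delta$ the same holds with one more exponential. Both results come from an elementary proof that Gowers anti-uniform functions of any order are nearly constant on progressions of polynomial length.
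\end{abstract}

\maketitle

\section{Introduction}

Write $[N]:=\{1,\dots,N\}$ and let $\cP_N$ be the set of primes in $[N]$. Following Rimani\'c and Wolf \cite{RW}, we denote by $\alpha_k(N)$ and $\alpha_k(\cP_N)$ the largest proportion of $[N]$, respectively of $\cP_N$, that a set without non-trivial $k$-term arithmetic progressions can occupy.

When $k$ is fixed, a great deal is now known. Kelley and Meka, then Leng, Sah and Sawhney, and most recently a preprint of OpenAI, give
\begin{align*}
\alpha_3(N)&\ll \exp(-c(\log N)^{1/12}) &&\text{\cite{KM}},\\
\alpha_k(N)&\ll_k \exp(-(\log\log N)^{c_k}) &&\text{\cite{LSS}},\\
\alpha_k(N)&\ll_k \exp(-(\log N)^{c_k}) &&\text{\cite{OAI}}.
\end{align*}
In the primes, the theorem of Green and Tao \cite{GT08} was sharpened in \cite{RW} to $\alpha_k(\cP_N)\ll_k\alpha_k((\log\log N)^{c_k})$, and by Ter\"av\"ainen and Wang \cite{TW} to $\alpha_k(\cP_N)\ll_k\exp(-(\log\log\log N)^{c_k})$. The bound in \cite{OAI} supersedes both, as it applies to every set as dense as the primes.

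None of these statements specifies how its constants depend on $k$. They therefore leave open a basic question: \emph{how long} a progression must a dense subset of $[N]$, or of $\cP_N$, contain? The best answer in the literature is still that of Gowers \cite{Go01}, who proved for $\delta\le1/2$ that
\begin{equation}\label{gowers}
\alpha_k(N)<\delta\qquad\text{whenever}\qquad N\geq 2^{2^{\delta^{-2^{2^{k+9}}}}}.
\end{equation}
Our main result removes two of the five exponentials in $k$.

\begin{thm}\label{main_int}
There is an absolute constant $C$ such that, for all $k\geq3$ and $0<\delta\leq1$,
\[
\alpha_k(N)<\delta\qquad\text{whenever}\qquad N\geq\exp\exp\big(C^k\log^2(2/\delta)\big).
\]
\end{thm}

It transfers to the primes, again uniformly in $k$, at the price of one exponential.

\begin{thm}\label{main_primes}
There is an absolute constant $C$ such that, for all $k\geq3$ and $0<\delta\leq1$,
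\[
\alpha_k(\cP_N)<\delta\qquad\text{whenever}\qquad N\geq\exp\exp\exp\big(C^k\log^2(2/\delta)\big).
\]
\end{thm}

Write $\log_{(s)}$ for the logarithm iterated $s$ times. For fixed $\delta$ and large $N$, a set of relative density $\delta$ thus contains a progression of length
\[
c\log_{(3)}N\ \text{ in the case of }[N],\qquad c\log_{(4)}N\ \text{ in the case of }\cP_N,
\]
where $c>0$ is absolute. In the integers, (\ref{gowers}) gives length of order $\log_{(5)}N$, and the transference argument of \cite{RW} loses two further logarithms. For fixed $k$ we do not improve on \cite{OAI}. Even there, however, Theorem \ref{main_int} gives a bound of the shape found in \cite{LSS}, with exponent $1/2$ for every $k$ and without nilsequences.

The argument has three parts. The main one, in Section \ref{sec_flat}, shows that anti-uniform functions are nearly constant on long progressions; its inductive core is proved in Appendices \ref{app_rec}--\ref{app_core}. Several ingredients are due to Gowers \cite{Go01}: applying the Balog--Szemer\'edi--Gowers theorem to a graph of large Fourier coefficients, covering that graph by multi-affine maps through sampling and interpolation, and finishing with Weyl's inequality. The saving comes from running the induction on a class of functions that is closed under fixing a variable. The progressions on which the Fourier spectrum becomes linear are then supplied by the inductive hypothesis itself, and Freiman's theorem is not needed. A related higher-order Bogolyubov theorem over finite fields was proved by Gowers and Mili\'cevi\'c \cite{GM}.

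In Section \ref{sec_int} we deduce Theorem \ref{main_int} by a density increment that uses all the structure at once, in the manner of Heath-Brown \cite{HB}, Szemer\'edi \cite{Sz} and Green and Tao \cite{GT09}. Section \ref{sec_primes} treats the primes along the lines of \cite{CFZ,RW}. There the result of Section \ref{sec_flat} is used a second time, to avoid the exponential loss in the dense model theorem. For fixed $k$ this loss was reduced to a quasipolynomial one in \cite{TW}, by means of nilsequences.

From now on all implied constants are absolute.

\section{Anti-uniform functions on long progressions}\label{sec_flat}

In this section $N$ is prime, and we identify $\ZZ_N$ with $[N]$. For real functions on $\ZZ_N$ put $\ip fg:=\E_xf(x)g(x)$ and
\[
\|f\|_{U^s}^{2^s}:=\E_{x\in\ZZ_N,\,h\in\ZZ_N^s}\prod_{\omega\in\{0,1\}^s}f(x+\omega\cdot h).
\]
Let $\cF_s(N)$ be the set of $F\colon\ZZ_N\to[-1,1]$ with $|\ip gF|\leq\|g\|_{U^s}$ for all real $g$. Let $\cD_s(N)$ be the convex hull of the \emph{dual functions}
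\[
x\mapsto\E_{h\in\ZZ_N^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}f_\omega(x+\omega\cdot h),\qquad f_\omega\colon\ZZ_N\to[-1,1].
\]
Both sets are compact, convex and symmetric, and $1\in\cD_s(N)\subseteq\cF_s(N)$ by the Gowers--Cauchy--Schwarz inequality.

\begin{definition}
A function $F$ on a finite set is \emph{$\eps$-flat} on a partition of that set if $\E|F-F'|\leq\eps$ for some $F'$ that is constant on each cell.
\end{definition}

If $F$ takes values in a closed interval, we may and shall take $F'$ to have values in the same interval. The central result of the paper is the following.

\begin{thm}[Flatness]\label{flat}
There is an absolute constant $C_1$ with the following property. Let $s\geq1$, $0<\eps\leq1/2$, $M\geq2$ and $T=\eps^{-C_1^s}$, and let $N\geq M^T$ be prime. Then every $F\in\cF_s(N)$ is $\eps$-flat on some partition of $[N]$ into at most $N/M$ arithmetic progressions, each of diameter at most $M^T$.
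\end{thm}

We derive it from a statement about functions of several variables. Write $e(t):=e^{2\pi it}$ and $e_N(t):=e(t/N)$. The \emph{Wiener norm} of the function $v\mapsto\sum_\xi c(\xi)e_N(\xi v)$ on $\ZZ_N$ is $\sum_\xi|c(\xi)|$.

\begin{definition}
A function $\Phi\colon\ZZ_N^s\to\CC$ is \emph{separately Wiener} if, whenever all but one of its variables are fixed, it has Wiener norm at most $1$ in the remaining variable. An \emph{$M$-box} in $\ZZ^n$ is a product of $n$ arithmetic progressions, its \emph{sides}, which all have length at least $M$ and all have the same step.
\end{definition}

\begin{prop}[Flatness on boxes]\label{boxes}
There is an absolute constant $C_2$ with the following property. Let $s,R\geq1$, $0<\eps\leq1/2$, $M\geq2$ and $T=(R/\eps)^{C_2^s}$, and let $N\geq M^T$ be prime. Suppose that we are given at most $R$ functions on $\ZZ_N^n$, each a separately Wiener function of some $s$ of the coordinates. Then all of them are $\eps$-flat on a single partition of $[N]^n$ into $M$-boxes whose sides have diameter at most $M^T$.
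\end{prop}

The proof is in Appendix \ref{app_core}. Both there and here we often \emph{cut} progressions: if $q\in\mathbb N$ and $M\geq1$, then a progression of step $d$ and length at least $2qM$ can be partitioned into progressions of step $qd$ with lengths in $[M,4M]$. The random sampling in the next proof is in the spirit of Croot and Sisask \cite{CS}.

\begin{proof}[Proof of Theorem \ref{flat} assuming Proposition \ref{boxes}]
We first treat $\cD_s(N)$, constructing an admissible exponent $T_s(\eps)$ by induction. Members of $\cD_1(N)$ are constant, so cutting $[N]$ into intervals gives $T_1(\eps)=3$. Now let $D\in\cD_{s+1}(N)$ and set
\[
\gamma=\frac\eps5,\quad t=\lceil\gamma^{-2}\rceil,\quad V=(18s)^s,\quad\rho=\frac{\gamma}{72s^2},\quad\eps'=\frac{\gamma\rho}V,\quad M_2=\Big(\frac M\rho\Big)^{T_s(\eps')},\quad M_1=\frac{4sM_2}\gamma.
\]
Averaging over $h_{s+1}$ first, we can write a dual function of order $s+1$ as $\E_{h\in\ZZ_N^s}\Phi(h)\Pi(x,h)$, where
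\[
\Phi(h)=\E_y\prod_{\omega\in\{0,1\}^s}f_{\omega1}(y+\omega\cdot h),\qquad\Pi(x,h)=\prod_{\omega\in\{0,1\}^s\setminus\{0\}}f_{\omega0}(x+\omega\cdot h).
\]
In each variable $h_j$, the function $\Phi$ has the form $\E_ya(y)b(y+h_j)$ with $|a|,|b|\leq1$. By Parseval's identity it is separately Wiener.

Sample $t$ dual functions independently from a convex combination representing $D$, and sample $\mathbf h=(h^{(1)},\dots,h^{(t)})\in\ZZ_N^{st}$ uniformly. By a second moment computation, the dual functions can be fixed so that
\[
\E_{\mathbf h}\E_x\big|D(x)-\E_{i\in[t]}\Phi_i(h^{(i)})\Pi_i(x,h^{(i)})\big|\leq t^{-1/2}\leq\gamma .
\]
By Proposition \ref{boxes} the $t$ functions $\Phi_i(h^{(i)})$ are $\gamma$-flat on a partition into $2M_1$-boxes. We cut these so that all side lengths lie in $[M_1,4M_1]$. Choosing the best cell $B$ and using the triangle inequality, we find $\lambda_i\in[-1,1]$ with
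\begin{equation}\label{localdual}
\E_x|D(x)-\E_i\lambda_iD_i(x)|\leq2\gamma,\qquad\text{where }D_i(x):=\E_{\mathbf h\in B}\Pi_i(x,h^{(i)}).
\end{equation}

Let $d$ be the step of $B$. As $4dM_2\le d(M_1-1)\leq N$, we can cut $[N]$ into progressions $P=\{x_0+dn:n\in[L]\}$ with $M_2\leq L\leq4M_2$. Their diameters are at most those of the sides of $B$. On such a $P$ we have
\[
D_i(x_0+dn)=\E_{m\in[L_1]\times\dots\times[L_s]}\prod_{\omega\neq0}g_\omega(n+\omega\cdot m)
\]
for some $g_\omega\colon\ZZ\to[-1,1]$ and $L_j\in[M_1,4M_1]$. Replace each condition $m_j\in[L_j]$ by $n+m_j\in[L_j]$. This changes the average by at most $2sL/M_1\leq2\gamma$, and all arguments $n+\omega\cdot m$ then lie in $[-4sM_1,4sM_1]$.

Take a prime $N'\in[9sM_1,18sM_1]$, so that $\rho N'\leq M_2\leq N'$. View each $g_\omega$ as a function on $\ZZ_{N'}$ using representatives in $(-N'/2,N'/2)$, and multiply it by $1_{[L_j]}$ if $\omega$ is the $j$th unit vector. The modified average is then exactly $N'^s/(L_1\cdots L_s)\leq V$ times a dual function of order $s$ on $\ZZ_{N'}$. Hence there is $D_P\in\cD_s(N')$ with
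\begin{equation}\label{reembed}
|\E_i\lambda_iD_i(x_0+dn)-VD_P(n)|\leq2\gamma\qquad(n\in[L]).
\end{equation}
By induction $D_P$ is $\eps'$-flat on a partition of $[N']$ into at most $\rho N'/M\leq L/M$ progressions. Restrict this partition to $[L]$. On $[L]$, the function $VD_P$ differs from one that is constant on cells by a total of at most $V\eps'N'\leq\gamma L$. With (\ref{localdual}) and (\ref{reembed}), this shows that $D$ is $5\gamma$-flat on a partition of $[N]$ into at most $N/M$ progressions.

All we needed is that $M^{T_{s+1}(\eps)}\geq(2M_1)^{(t/\gamma)^{C_2^s}}$. We may therefore take
\[
T_{s+1}(\eps)\leq\eps^{-2^{O(s)}}T_s(\eps'),\qquad\text{where }\eps'\geq\eps^2(2s)^{-O(s)}.
\]
All the accuracies that occur on iterating this are at least $\eps^{2^{O(s)}}$. Thus $T_s(\eps)\leq\eps^{-2^{O(s)}}$.

Finally let $F\in\cF_s(N)$ and $\lambda=(2/\eps)^{2^s}$. By the minimax theorem, and by testing $g$ against its own dual function,
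\[
\min_{D\in\cD_s(N)}\E|F-\lambda D|=\max_{|g|\leq1}\min_{D\in\cD_s(N)}\ip g{F-\lambda D}\leq\max_{|g|\le1}\big(\|g\|_{U^s}-\lambda\|g\|_{U^s}^{2^s}\big)\leq\eps/2.
\]
It remains to apply the first part to a minimising $D$, with accuracy $\eps/(2\lambda)$.
\end{proof}

\section{Proof of Theorem \ref{main_int}}\label{sec_int}

For a function $f$ on a cyclic group of prime order greater than $k$, write
\[
\Lambda(f):=\E_{x,d}f(x)f(x+d)\cdots f(x+(k-1)d).
\]
The generalised von Neumann inequality \cite{Go01} gives $|\Lambda(f)-\Lambda(g)|\leq k\|f-g\|_{U^{k-1}}$ when $f$ and $g$ take values in $[0,1]$. We write $F_+:=\max(F,0)$. The use of the minimax theorem to construct a model function follows \cite{Go10,RTTV}.

\begin{prop}[Density increment]\label{increment}
There is an absolute constant $C_3$ with the following property. Let $k\geq3$, $0<\beta\leq1$ and $M\geq2$, and suppose that $\alpha_k(L)\leq\beta$ for all $L\geq M$. Then
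\[
\alpha_k(N)\leq\Big(1-\frac1{4k^2}\Big)\beta\qquad\text{for all }N\geq M^T,\quad\text{where }T=(2/\beta)^{C_3^k}.
\]
\end{prop}

\begin{proof}
Put $\eps=(\beta/2)^{8^k}$. On replacing $M$ by $M^{1/\eps}$ we may assume that $M\geq1/\eps$. Suppose that $A\subseteq[N]$ has no non-trivial $k$-term progression, and that $|A|>(1-1/(4k^2))\beta N$. We work in $\ZZ_{N'}$ for a prime $N'\in[2N,4N]$. A progression modulo $N'$ with all its terms in $[N]$ is a progression of integers, so $\Lambda(1_A)=|A|/N'^2\leq\eps$.

Let $F\in\cF_{k-1}(N')$. If $C_3$ is large enough, Theorem \ref{flat} shows that $F$, and hence $F_+$, is $\eps$-flat on a partition into at most $N'/M^2$ progressions. Intersect these with $[N]$. The intersections of length less than $M$ cover at most $\eps N'$ points, and $A$ has density at most $\beta$ in each of the others. Therefore
\[
\ip{1_A}F\leq\ip{1_A}{F_+}\leq\beta\ip{1_{[N]}}{F_+}+3\eps=\ip{\beta1_{[N]}1_{F>0}}F+3\eps.
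\]
By the minimax theorem there is a single $g$ with $0\leq g\leq\beta1_{[N]}$ such that $\ip{1_A-g}F\leq3\eps$ for every $F\in\cF_{k-1}(N')$. Taking for $F$ the dual function of $1_A-g$, we obtain
\begin{equation}\label{fewaps}
\Lambda(g)\leq\eps+k(3\eps)^{2^{1-k}}<\frac{\beta^k}{32k}.
\end{equation}

Taking $F=1$ instead, we see that $h:=1_{[N]}-g/\beta$, which has values in $[0,1]$, satisfies
\[
\sum_xh(x)\leq\frac N{4k^2}+\frac{12\eps N}\beta\leq\frac N{2k^2}.
\]
The progressions in $[N]$, including trivial and decreasing ones, correspond to pairs of endpoints that are congruent modulo $k-1$. So there are at least $N^2/k$ of them, and at most $N$ have a given point in a given position. Since $\prod_j(1-h_j)\geq1-\sum_jh_j$ for $h_j\in[0,1]$, it follows that
\[
N'^2\Lambda(g)\geq\beta^k\Big(\frac{N^2}k-kN\cdot\frac N{2k^2}\Big)=\frac{\beta^kN^2}{2k}.
\]
This contradicts (\ref{fewaps}).
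\end{proof}

\begin{proof}[Proof of Theorem \ref{main_int}]
Start with $\beta=1$ and $M=2$, and apply Proposition \ref{increment} until $\beta<\delta$. This takes at most $4k^2\log(1/\delta)+1$ steps. Each step multiplies $\log M$ by at most $(2/\delta)^{C_3^k}$, so at the end $\log\log M\leq2^{O(k)}\log^2(2/\delta)$.
\end{proof}

\section{Proof of Theorem \ref{main_primes}}\label{sec_primes}

Put $\cL=\log N$. Our hypothesis is that $\log\log\cL\geq C^k\log^2(2/\delta)$, where $C$ is chosen last. Any quantity below of size $\exp\exp(2^{O(k)}\log^2(2/\delta))$ is therefore smaller than any of the powers $\cL^{2^{-O(k)}}$ that occur. We use this without further comment.

Suppose that $A\subseteq\cP_N$ has relative density at least $\delta$ and no non-trivial $k$-term progression. Let $w=\cL/4$ and $W=\prod_{p\leq w}p\leq\sqrt N$, and choose a prime $N'\in[2N/W,4N/W]$. By the pigeonhole principle there is $b\in[W]$, coprime to $W$, such that
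\[
B:=\{n:Wn+b\in A,\ Wn+b>\sqrt N\}\subseteq[1,N'/2]\qquad\text{satisfies}\qquad|B|\gg\frac{\delta N}{\phi(W)\cL}.
\]
We work in $\ZZ_{N'}$, identified with $[N']$.

Our majorant is the enveloping sieve of Ramar\'e and Ruzsa \cite{RR}. We prove the estimates we need, since they must be uniform in $k$. Let $m=k2^{k-1}$ and $z=N^{1/(24m)}$. In this section $q$ and $q_i$ denote squarefree integers coprime to $W$, and $\omega(q)$ is the number of prime factors of $q$. For $p>w$ let $\chi_p(n)=-1$ if $p\mid Wn+b$, and $\chi_p(n)=1/(p-1)$ otherwise. Put $\chi_q=\prod_{p\mid q}\chi_p$ and
\[
S:=\sum_{q\leq z}\frac1{\phi(q)},\qquad\nu:=\frac1S\Big(\sum_{q\leq z}\chi_q\Big)^2,\qquad f:=S1_B.
\]
Then $\nu=S$ on $B$, so $0\leq f\leq\nu$. The standard bounds $\frac{\phi(W)}W\log z\leq S\ll\log z$ give
\begin{equation}\label{fprops}
\E f\gg\delta/m,\qquad\Lambda(f)\leq S^k/N'\leq N^{-1/4}.
\end{equation}

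Since $\chi_p^2=\frac1{p-1}-\frac{p-2}{p-1}\chi_p$, expanding the square gives
\begin{equation}\label{expansion}
\nu=\sum_{q\leq z^2}a_q\chi_q,\qquad a_1=1,\qquad|a_q|\leq3^{\omega(q)}.
\end{equation}
Indeed, $\chi_q$ arises from the products $\chi_{q_1q_3q_4}\chi_{q_2q_3q_4}$ with $q_1q_2q_3=q$, with a coefficient of size at most $1/\phi(q_4)$. The sum over $q_4$ is at most $S$, with equality when $q=1$.

Define $\eta=\cL^{-2^{-O(k)}}$ and $Q$ by
\[
\eta^{-100C_1^{k-1}}=\cL^{1/4},\qquad Q=\exp(\eta^{-3}).
\]
Write $\nu=\nu^\flat+\nu^\sharp$, where $\nu^\flat$ consists of the terms of (\ref{expansion}) with $q\leq Q$.

Recall from \cite{CFZ,RW} that $\nu$ satisfies the \emph{$(k,\lambda)$-linear forms condition} if the product of $\nu$ over any subfamily of the $m$ forms
\begin{equation}\label{forms}
\sum_{i\neq j}(j-i)x_i^{(\omega_i)},\qquad j\in[k],\quad\omega\in\{0,1\}^{[k]\setminus\{j\}},
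\end{equation}
has mean within $\lambda$ of $1$.

\begin{lem}\label{sieve}
The function $\nu$ satisfies the $(k,\cL^{-1/2})$-linear forms condition. Moreover $\|\nu^\sharp\|_{U^{k-1}}^{2^{k-1}}\ll Q^{-1/2}$ and $\E(\nu^\flat)^2\ll(\log Q)^9$.
\end{lem}

\begin{proof}
Let $(\psi_i)$ be a subfamily of (\ref{forms}), or the family of forms defining the $U^{k-1}$-norm. These forms have distinct supports and coefficients of size less than $k$. They are therefore pairwise linearly independent modulo every $p>w$.

To estimate $\E_x\prod_i\chi_{q_i}(\psi_i(x))$, divide the range of $x$ into cubes of side $\prod_iq_i\leq z^{2m}$. Outside a proportion $O(mk^2z^{2m}/N')$ of the points, the cubes are complete and no $\psi_i$ wraps around modulo $N'$ within a cube. Since $\sum|a_q|\leq z^4$, the exceptional points contribute $O(N^{-1/5})$ even after summing over all $(q_i)$ with the weights $\prod_i|a_{q_i}|$.

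On each remaining cube the mean factorises over primes. A prime dividing exactly one $q_i$ gives the factor $0$. A prime dividing at least two gives a factor of size at most $4/p^2$, because $|\chi_p|$ is at most $1$ and has mean $2/p$. By (\ref{expansion}), therefore,
\[
\Big|\E_x\prod_i\nu(\psi_i(x))-1\Big|\leq\prod_{p>w}\Big(1+\frac{4^{m+1}}{p^2}\Big)-1+O(N^{-1/5})\leq\cL^{-1/2}.
\]
For $\nu^\sharp$, the least common multiple $\ell$ of the $q_i$ exceeds $Q$. Inserting the factor $(\ell/Q)^{1/2}$ gives the bound $Q^{-1/2}\prod_{p>w}(1+4^{m+1}p^{-3/2})+O(N^{-1/5})\ll Q^{-1/2}$.

Lastly, the mean of $\chi_q\chi_{q'}$ over a period is $1_{q=q'}/\phi(q)$. Hence $\E(\nu^\flat)^2\ll\sum_{q\leq Q}9^{\omega(q)}/\phi(q)\ll(\log Q)^9$.
\end{proof}

Let $\cC$ be the convex hull of the functions
\[
y\mapsto\E\Big[\prod_{i=1}^{k-1}u_i(x)\ \Big|\ x_1+\dots+x_{k-1}=y\Big],
\]
where $u_i\colon\ZZ_{N'}^{k-1}\to[-1,1]$ does not depend on $x_i$. Repeated use of the Cauchy--Schwarz inequality shows that $\cC\subseteq\cF_{k-1}(N')$. As Zhao \cite{Zh} observed, $\cC$ is closed under multiplication: in a product of two such averages, write the second point as $x+x'$ with $\sum_ix_i'=0$, and fix $x'$.

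\begin{lem}[Dense model]\label{model}
There is $g\colon\ZZ_{N'}\to[0,1]$ with $|\ip{f-g}F|\ll\eta$ for all $F\in\cC$.
\end{lem}

\begin{proof}
It suffices to prove that $|\ip{\nu-1}{F_+}|\ll\eta$ for every $F\in\cC$. For then $\ip fF\leq\ip\nu{F_+}\leq\ip{1_{F>0}}F+O(\eta)$, and the minimax theorem and the symmetry of $\cC$ supply $g$.

On $[-1,1]$ we have the binomial expansion $|t|=1-\sum_{j\geq1}c_j(1-t^2)^j$, where $0<c_j\ll j^{-3/2}$. Put
\[
P(t):=\frac12\Big(t+1-\sum_{j\leq\eta^{-2}}c_j(1-t^2)^j\Big).
\]
This polynomial maps $[-1,1]$ to $[0,1]$, is $1$-Lipschitz there, and differs from $t_+$ by $O(\eta)$. The absolute values of its coefficients sum to $e^{O(\eta^{-2})}$. As $\E|\nu-1|\ll1$, we may replace $F_+$ by $P(F)$. All powers of $F$ lie in $\cC$, so by Lemma \ref{sieve}
\[
|\ip{\nu^\sharp}{P(F)}|\leq e^{O(\eta^{-2})}\|\nu^\sharp\|_{U^{k-1}}\ll\eta.
\]

To treat $\nu^\flat-1$, apply Theorem \ref{flat} with $M=\exp(\cL^{1/4})$ and $\eps=\eta^{100}$. It gives a partition into at most $N'/M$ progressions of diameter at most $\exp(\cL^{1/2})$. It also gives a function $F'$ with values in $[0,1]$, constant on cells, such that $\E|P(F)-F'|\leq\eta^{100}$. Since $\E(\nu^\flat-1)^2\ll\eta^{-27}$, we may replace $P(F)$ by $F'$ at a cost of $O(\eta)$.

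Call a cell \emph{long} if it has at least $\sqrt M$ elements. The other cells cover a proportion at most $M^{-1/2}$ of $[N']$. Call a long cell \emph{good} if no prime $p\in(w,Q]$ divides $Wn+b$ for all $n$ in the cell. The step $d$ of a long cell has $O(\cL^{1/2})$ prime factors, so
\begin{equation}\label{step}
\sum_{p\mid d,\ p>w}\frac1p\ll\cL^{-1/2}.
\end{equation}
For $q\leq Q$, the mean of $\chi_q$ on a good cell is $1_{q\mid d}/\phi(q)+O(QM^{-1/2})$. By (\ref{expansion}) and (\ref{step}), the mean of $\nu^\flat$ on that cell is $1+O(\cL^{-1/2})$. So the good cells contribute $O(\cL^{-1/2})$ to $\ip{\nu^\flat-1}{F'}$.

We claim that the other cells cover a proportion $O(\cL^{-1/2})$ of $[N']$. By the Cauchy--Schwarz inequality their contribution is then $O(\eta^{-14}\cL^{-1/4})=O(\eta)$, as required.

For the claim we use the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}. It states that if one class modulo each of some primes $p\leq Q$ is removed from $[L]$, then for $u\geq1$ there remain $(1+O(e^{-u}))L\prod_p(1-1/p)+O(Q^u)$ integers. Take $u=\cL^{1/5}$, and count those $n$ for which $Wn+b$ has no prime factor in $(w,Q]$. By (\ref{step}), their density is
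\[
(1+O(\cL^{-1/2}))\prod_{w<p\leq Q}(1-1/p)\gg1/\log Q
\]
both in $[N']$ and in every good cell. The other long cells contain no such $n$, and the short cells contain a negligible number. Comparing the two counts proves the claim.
\end{proof}

The last ingredient is the counting lemma of Conlon, Fox and Zhao \cite{CFZ}, which was quantified in \cite{RW}. We need its dependence on $k$, and so give a proof in Appendix \ref{app_count}.

\begin{prop}[Counting lemma]\label{counting}
Let $0<\eps,\lambda\leq1$, and let $\nu$ satisfy the $(k,\lambda)$-linear forms condition. Suppose that $0\leq f\leq\nu$, $0\leq g\leq1$ and $|\ip{f-g}F|\leq\eps$ for all $F\in\cC$. Then
\[
|\Lambda(f)-\Lambda(g)|\ll k\big(\eps+\lambda^{2^{-k}}\big)^{2^{-k}}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main_primes} assuming Proposition \ref{counting}]
Take $g$ from Lemma \ref{model}. By (\ref{fprops}), Lemma \ref{sieve} and Proposition \ref{counting},
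\[
\delta_1:=\E g\gg\delta/m\qquad\text{and}\qquad\Lambda(g)\leq\cL^{-2^{-O(k)}}.
\]
By Theorem \ref{main_int} there is an integer $M_0\leq\exp\exp(2^{O(k)}\log^2(2/\delta))$ with $\alpha_k(M_0)<\delta_1/4$.

We finish with Varnavides' averaging argument. The set $\{g\geq\delta_1/2\}$ has density at least $\delta_1/2$. Hence, for a proportion at least $\delta_1/4$ of the pairs $(x,d)$, the set $\{i\in[M_0]:g(x+id)\geq\delta_1/2\}$ has density at least $\delta_1/4$ and so contains a non-trivial $k$-term progression. There are at most $M_0^2$ such progressions in $[M_0]$, so $\Lambda(g)\geq(\delta_1/4)^{k+1}M_0^{-2}$. This is a contradiction once $C$ is large.
\end{proof}

\section{Remarks}

Applying Theorem \ref{flat} to the dual function of $f\colon\ZZ_N\to[-1,1]$ gives a local inverse theorem. If $\|f\|_{U^s}\geq\rho$, $c=(\rho/2)^{2^{O(s)}}$ and $N^c\geq2$, then $[N]$ has a partition into at most $N^{1-c}$ progressions $P$ with $\sum_P|\sum_{x\in P}f(x)|\geq\rho^{2^s}N/2$. The corresponding exponents in \cite{Go01} are doubly exponential in $s$.

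We have not been able to replace $C^k$ by a polynomial in $k$, which would make Theorem \ref{main_int} doubly exponential. Each of our inductions raises the accuracy to a constant power at every step, and so does the passage from $\Lambda$ to the $U^{k-1}$-norm. The extra exponential in Theorem \ref{main_primes} has a different source: our dense model is accurate only to a power of $\log N$.

\appendix

\section{Simultaneous recurrence}\label{app_rec}

For fixed degree the results of this appendix are classical; see Schmidt \cite{Sch} and \cite[Appendix A]{GT09}. We include proofs in order to track the degree. Write $\|t\|$ for the distance from $t$ to $\ZZ$.

\begin{lem}[Weyl]\label{weyl}
Let $\ell\geq1$ and $0<\kappa\leq1/2$. There is an integer $Y\leq\kappa^{-2^{O(\ell)}}$ such that, whenever $|\E_{q\in[Q]}e(\beta q^\ell)|\geq\kappa$, we have $\|r\beta\|\leq YQ^{-\ell}$ for some $r\in[Y]$.
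\end{lem}

\begin{proof}
The conclusion is trivial if $Q^\ell\leq Y$. So we may assume that $Q$ exceeds any given quantity of the form $\kappa^{-2^{O(\ell)}}$. Weyl differencing \cite[Lemma 2.3]{Va} gives
\[
\sum_{|h_1|,\dots,|h_{\ell-1}|<Q}\min\big(Q,\|\ell!\,\beta h_1\cdots h_{\ell-1}\|^{-1}\big)\geq(\kappa/2)^{2^{\ell-1}}(2Q)^\ell.
\]
Consider the following assertion: for some positive integer $r_j\leq1/\rho_j$,
\[
\|r_j\beta h_{j+1}\cdots h_{\ell-1}\|\leq\rho_j^{-1}Q^{-j-1}\quad\text{for a proportion at least $\rho_j$ of }[Q]^{\ell-1-j}.
\]
On discarding the tuples with a zero entry, we obtain it for $j=0$, with $r_0=\ell!$ and $\rho_0=\kappa^{2^{O(\ell)}}$.

We now use Vinogradov's lemma \cite[Lemma 3.2]{GT12}. It states that if $0<\rho<1/2$, $\lambda\leq\rho/4$ and $\|\theta h\|\leq\lambda$ for at least $\rho Q$ values $h\in[Q]$, then $\|r\theta\|\leq\lambda\rho^{-O(1)}/Q$ for some positive integer $r\leq\rho^{-O(1)}$. It applies in the variable $h_{j+1}$, with $\rho=\rho_j/2$, for a proportion at least $\rho_j/2$ of the choices of the other variables. Pigeonholing on $r$ gives the assertion for $j+1$, with $\rho_{j+1}=\rho_j^{O(1)}$. The case $j=\ell-1$ is the lemma.
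\end{proof}

\begin{lem}\label{schmidt}
Let $\theta\in\RR^R$, $\ell\geq1$ and $X\geq2$. There is a positive integer $q\leq X^{2^{O(\ell)}R^3}$ with $\|q^\ell\theta_i\|\leq1/X$ for all $i$.
\end{lem}

\begin{proof}
Let $H=\lceil(RX)^4\rceil$ and $\kappa=\frac14(2H+1)^{-R}$, and put
\[
G(x):=\prod_{i=1}^R\cos^{2H}(\pi x_i)=\sum_{h\in\ZZ^R,\ |h_i|\leq H}b_he(h\cdot x).
\]
The $b_h$ are non-negative, sum to $1$, and satisfy $b_0\geq4\kappa$. If some $\|x_i\|$ exceeds $1/X$, then $G(x)\leq\exp(-\pi^2H/X^2)<\kappa$. Take $Y$ from Lemma \ref{weyl}, and put $\Delta_0=(RH)^R$ and $Z=4R\Delta_0Y$. Since $Z^{R+1}\leq X^{2^{O(\ell)}R^3}$, it suffices to derive a contradiction from the assumption that $G(q^\ell\theta)<\kappa$ for all $q\in[Z^{R+1}]$.

Put $Q_j=Z^{R+1-j}$. For each $j\leq R+1$ we shall find linearly independent frequencies $h^{(1)},\dots,h^{(j)}$ of $G$, and $r\in[Z^j]$, such that $\|r^\ell h^{(i)}\cdot\theta\|\leq Q_j^{-\ell}$ for all $i\leq j$. This is trivial for $j=0$ and absurd for $j=R+1$.

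Suppose that it has been done for some $j\leq R$. Let $\Delta\leq\Delta_0$ be the absolute value of a non-zero $j\times j$ minor of the $h^{(i)}$, with $\Delta=1$ if $j=0$. If a frequency $h$ lies in their span, Cramer's rule gives $\Delta h=\sum_ia_ih^{(i)}$ with integers $|a_i|\leq\Delta_0$. For $q\leq Q':=Q_j/(4R\Delta_0)$ we therefore have
\[
\|(\Delta rq)^\ell h\cdot\theta\|\leq R(\Delta_0q/Q_j)^\ell\leq1/4.
\]
So these frequencies contribute at least $b_0\geq4\kappa$ to the real part of $\E_{q\in[Q']}G((\Delta rq)^\ell\theta)$. This average is less than $\kappa$, so some frequency $h^{(j+1)}$ outside the span satisfies
\[
|\E_{q\in[Q']}e((\Delta rq)^\ell h^{(j+1)}\cdot\theta)|\geq\kappa.
\]
Lemma \ref{weyl} gives $r'\in[Y]$ with $\|r'(\Delta r)^\ell h^{(j+1)}\cdot\theta\|\leq YQ'^{-\ell}$. Then $\|(r'\Delta r)^\ell h^{(i)}\cdot\theta\|\leq(Y/Q')^\ell=Q_{j+1}^{-\ell}$ for all $i\leq j+1$. We may thus replace $r$ by $r'\Delta r\le Z^{j+1}$.
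\end{proof}

A polynomial is \emph{multi-affine} if it has degree at most one in each variable.

\begin{lem}\label{polyflat}
Let $M\geq2$, and let $P_1,\dots,P_R$ be real multi-affine polynomials on $\ZZ^n$, each involving at most $s$ variables. For some $T=(2^sR)^{O(s)}$, every product of $n$ intervals of length at least $M^T$ can be partitioned into $M$-boxes so that $\|P_i(m)-P_i(m')\|\leq1/M$ for all $i$ and all $m,m'$ in the same box.
\end{lem}

\begin{proof}
Let $E$ be a large constant power of $2^sR$, and put $M_\ell=M^{E^\ell}$. Suppose that the polynomials have degree at most $\ell$, where $1\leq\ell\leq s$, and that the intervals have length at least $M_\ell$.

Apply Lemma \ref{schmidt} to the at most $2^sR$ coefficients of degree $\ell$, with $X=M_{\ell-1}^{6s}$. The resulting $q$ satisfies $2qM_{\ell-1}\leq M_\ell$. Cut each interval into progressions of step $q$ with lengths in $[M_{\ell-1},4M_{\ell-1}]$, and parametrise each resulting box by a product of intervals starting at $1$. In these coordinates the degree $\ell$ part of each polynomial is within $2^s(4M_{\ell-1})^s/X\leq1/(2sM)$ of an integer. The rest is multi-affine of degree at most $\ell-1$.

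Doing this for $\ell=s,\dots,1$ proves the lemma with $T=E^s$.
\end{proof}

\section{Multi-affine maps}\label{app_affine}

Here $N$ is prime. Recall that $\varphi$ is a \emph{Freiman $r$-homomorphism} if $\sum_{i\leq r}y_i=\sum_{i\leq r}y_i'$ implies $\sum_{i\leq r}\varphi(y_i)=\sum_{i\leq r}\varphi(y_i')$. A set of pairs is \emph{covered} by some maps if it lies in the union of their graphs.

\begin{lem}\label{freiman}
Let $Y\subseteq[L]$ with $|Y|\geq\sigma L$, and suppose that $H:=\lceil2/\sigma\rceil<N$. Then the graph of any Freiman $3H^2$-homomorphism $\varphi\colon Y\to\ZZ_N$ is covered by $H$ affine maps $\ZZ\to\ZZ_N$.
\end{lem}

\begin{proof}
Let $1\leq a\leq L/H$ be an integer. The sets $Y+ja$ with $0\leq j\leq H$ lie in $[2L]$, so two of them meet. Thus $ja=y-y'$ for some $j\in[H]$ and $y,y'\in Y$. Put $\lambda(a)=j^{-1}(\varphi(y)-\varphi(y'))$.

After clearing denominators, comparing two representations of $a$, or representations of $a$, $a'$ and $a+a'$, gives an additive relation in $Y$ with at most $3H^2$ terms on each side. Hence $\lambda$ is well defined and additive, and so $\lambda(a)=a\lambda(1)$. Taking $j=1$ shows that $\varphi$ is affine on the part of $Y$ in any half-open interval of length $L/H$.
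\end{proof}

The next lemma is a form of Gowers's sampling and interpolation argument \cite[Section 16]{Go01}.

\begin{lem}\label{interpolate}
Let $I=[L_1]\times\dots\times[L_p]$ with $p\ge1$ and all $L_j\leq N$, and let $\Gamma\subseteq I\times\ZZ_N$. Suppose that the part of $\Gamma$ above each axis-parallel line is covered by $H$ affine maps, and let $0<\theta\leq1/2$. Then all but at most $\theta|I|$ elements of $\Gamma$ are covered by at most $(H/\theta)^{20^p}$ multi-affine maps.
\end{lem}

\begin{proof}
The case $p=1$ is trivial, so let $p\geq2$. Above each line in the last direction, partition $\Gamma$ into at most $H$ classes, each covered by one affine map. Let $b=\lceil4H/\theta\rceil$, and choose $y_1,\dots,y_b\in[L_p]$ independently and uniformly. Call an element of $\Gamma$ \emph{determined} if its $p$th coordinate is sampled, or if its class contains two elements whose $p$th coordinates are sampled.

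Fix a class, with set $Y$ of $p$th coordinates, and take one more sample $y_0$. At most two indices $i\in\{0,\dots,b\}$ can have the following property: $y_i\in Y$, no other sample equals $y_i$, and the other samples take at most one value in $Y$. By symmetry the index $0$ has this property with probability at most $2/b$. The expected number of undetermined elements of $\Gamma$ is therefore at most $2H|I|/b\leq\theta|I|/2$. Fix a sample that achieves this, and delete those elements.

Apply the inductive hypothesis to each sampled slice of $\Gamma$, with $\theta/(2b)$ in place of $\theta$. Delete every class that contains an uncovered element of a sampled slice. This removes at most $\theta|I|/2$ further elements.

Suppose that at most $q$ maps are used on each slice. Every remaining element is covered by one of these maps, or by a map of the form
\[
(u,y)\mapsto\mu(u)+\frac{y-y_i}{y_j-y_i}\big(\mu'(u)-\mu(u)\big),\qquad y_i\neq y_j,
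\]
where $\mu$ and $\mu'$ are used on the slices at $y_i$ and $y_j$. This makes at most $2(bq)^2$ multi-affine maps. With $X=H/\theta\geq2$ we have $b\leq5X$ and $2bH/\theta\leq X^6$. Hence $2(bq)^2\leq X^{8+12\cdot20^{p-1}}\leq X^{20^p}$.
\end{proof}

\section{Separately Wiener functions}\label{app_core}

\begin{proof}[Proof of Proposition \ref{boxes}]
We construct an admissible exponent $T_s(R,\eps)$ by induction on $s$. For $s=0$ the functions are constant, and cutting into intervals gives $T_0=3$.

Let $s\geq1$ and put $\eta=(\eps/(100s))^2$. At the cost of a factor $1/\eta$ in the exponent we may assume that $M\geq1/\eta$. We may also assume that $N$ exceeds any fixed power of $1/\eta$.

There are at most $Rs$ ways to choose one of the functions $\Phi$ and one of its variables $v$. We shall find a partition such that, for every choice,
\begin{equation}\label{goal}
\E|\Phi(x)-\Phi(x')|\leq\eps/s.
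\end{equation}
Here $x$ is uniform in $[N]^n$, and $x'$ is obtained from it by resampling the coordinate $v$ within the cell of $x$. Resampling the $s$ variables in turn then shows that $\Phi$ is $\eps$-flat. We describe the construction for one choice. The partitions in Steps 3 and 6 are made for all choices at once.

Let $u\in\ZZ_N^{s-1}$ denote the other variables of $\Phi$, and write
\[
\Phi(u,v)=\sum_\xi c_u(\xi)e_N(\xi v),\qquad\Gamma:=\{(u,\xi):|c_u(\xi)|\geq\eta\}.
\]
Since $\sum_\xi|c_u(\xi)|\leq1$, at most $1/\eta$ pairs of $\Gamma$ lie above each $u$. By Parseval's identity, the pairs outside $\Gamma$ contribute at most $\sqrt\eta$ to $\Phi$ in the $L^1$-norm.

We shall delete some pairs from $\Gamma$, in a way that may depend on the cell. The \emph{cost} of a deletion is the average, over $x\in[N]^n$, of the number of deleted pairs above the $u$-coordinates of $x$. It bounds the resulting $L^1$-error. If $s=1$ then $\Gamma$ is already covered by $1/\eta$ constant maps, so we take the partition in Step 3 from the case $s=0$ and go directly to Step 6.

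\medskip
\noindent\textbf{Step 1: pieces of small doubling.}
Fix an axis-parallel line in $\ZZ_N^{s-1}$, parametrised by its free coordinate $y$. Suppose that $|Y|\geq\eta^2N$ and that $(y,\xi(y))\in\Gamma$ for all $y\in Y$. Choose $b(y)$ of modulus $1$ with $b(y)c_y(\xi(y))>0$, and put $g_v(y)=1_Y(y)b(y)e_N(-\xi(y)v)$. Since $\Phi$ has Wiener norm at most $1$ in $y$,
\[
\eta^3\leq\E_v\E_yg_v(y)\Phi(y,v)\leq\E_v\max_\zeta|\widehat{g_v}(\zeta)|\leq\Big(\E_v\sum_\zeta|\widehat{g_v}(\zeta)|^4\Big)^{1/4}.
\]
Expanding the last expression, we see that the graph of $\xi$ contains at least $\eta^{12}N^3$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.31]{TV}, the graph has a subset $A$ with
\[
|A|\geq N/K,\qquad|A-A|\leq K|A|,\qquad\text{where }K=\eta^{-O(1)}.
\]
Call $A$ a \emph{piece}, set it aside, and repeat. We obtain at most $K/\eta$ pieces. The pairs left over lie above fewer than $\eta^2N$ points of the line, and we delete them. Doing this for every line, starting from the original $\Gamma$ in each direction, costs at most $(s-1)\eta$.

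Now set
\[
\sigma=\frac{\eta^3}{3K},\qquad H=\lceil2/\sigma\rceil,\qquad r=3H^2,
\]
and for each piece let $Z_A:=\{\zeta:(0,\zeta)\in rA-rA\}$. As $A$ is a graph, $A+(\{0\}\times Z_A)$ has exactly $|A||Z_A|$ elements. This set lies in $(r+1)A-rA$, which has at most $K^{2r+1}|A|$ elements by the Pl\"unnecke--Ruzsa inequality \cite[Section 6.5]{TV}. Hence $|Z_A|\leq K^{2r+1}$.

\medskip
\noindent\textbf{Step 2: test points.}
Put
\[
\kappa=\frac\eta{10},\qquad\tau=\frac{\eta^2\kappa^2}5,\qquad t=\big\lceil\log_2(K^{2r+1}\eta^{-2})\big\rceil,\qquad J=\Big\lceil\frac{32r}\eta+\frac1{\kappa\tau}\Big\rceil.
\]
Both $t$ and $J$ are at most $\eta^{-O(1)}$. Choose $v_0,v_1,\dots,v_t\in\ZZ_N$ independently and uniformly.

Call a piece $A$ \emph{separated} if every non-zero $\zeta\in Z_A$ satisfies $\|\zeta v_i/N\|>1/8$ for some $i\in[t]$. This fails with probability at most $|Z_A|2^{-t}\leq\eta^2$. Call $u$ \emph{resolved} if
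\[
\sum_{\xi\neq\xi',\ \|(\xi-\xi')v_0/N\|\leq2\tau}|c_u(\xi)c_u(\xi')|\leq\kappa^2.
\]
The sum has expectation at most $5\tau$, so this too fails with probability at most $\eta^2$. Delete all pairs that lie in a piece that is not separated, or above a point that is not resolved. We fix $v_0,\dots,v_t$ so that the cost is at most $s\eta$.

\medskip
\noindent\textbf{Step 3: the inductive hypothesis.}
The functions
\[
\Phi_{i,j,j'}(u):=\Phi(u,jv_0+j'v_i)\qquad(i\in[t],\ j,j'\in[J])
\]
are separately Wiener in $s-1$ variables. Put $\eps'=\eta^2\kappa/(stJ^2)$. Over all choices of $\Phi$ and $v$ there are at most $R/\eps'$ such functions. By induction they are all $\eps'$-flat on a partition into $M_1$-boxes, where $M_1$ will be fixed in Step 6.

Let $B$ be a cell, and let $B'$ be its projection to the $u$-coordinates. Let $a_{i,j,j'}$ be the constant that approximates $\Phi_{i,j,j'}$ on $B$. Call $u\in B'$ \emph{typical} if
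\[
\E_{j,j'\in[J]}|\Phi_{i,j,j'}(u)-a_{i,j,j'}|\leq\kappa\qquad\text{for every }i\in[t].
\]
By Markov's inequality this fails for a proportion at most $t\eps'/\kappa\leq\eta^2$ of $x\in[N]^n$. Deleting the pairs above atypical points costs at most $\eta$.

\medskip
\noindent\textbf{Step 4: matching frequencies within a cell.}
Suppose that some pair survives in $B$, and fix a point $u_0\in B'$ that is typical and resolved.

\smallskip
\noindent\textbf{Claim.} \emph{For every surviving pair $(u,\xi)$ with $u\in B'$ there is $\xi_0$ such that}
\begin{equation}\label{match}
|c_{u_0}(\xi_0)|\geq\eta/3\qquad\text{and}\qquad\|(\xi-\xi_0)v_i/N\|\leq\frac1{16r}\quad\text{for all }i\in[t].
\end{equation}

To prove this, let $E(\beta):=\E_{j\in[J]}e_N(j\beta)$, so that $|E(\beta)|\leq\min(1,(2J\|\beta/N\|)^{-1})$. For $u'\in\{u,u_0\}$ consider
\[
S_i(u'):=\E_{j,j'}\Phi_{i,j,j'}(u')e_N(-\xi(jv_0+j'v_i))=\sum_\zeta c_{u'}(\zeta)E((\zeta-\xi)v_0)E((\zeta-\xi)v_i).
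\]
Let $I=\{\zeta:\|(\zeta-\xi)v_0/N\|\leq\tau\}$. The terms with $\zeta\notin I$ contribute at most $1/(2J\tau)\leq\kappa$. Let $a$ be the sum and $a_*$ the maximum of $|c_{u'}(\zeta)|$ over $I$. Since $u'$ is resolved,
\[
(a-a_*)^2\leq a^2-aa_*\leq a^2-\sum_{\zeta\in I}|c_{u'}(\zeta)|^2\leq\kappa^2.
\]
Thus $S_i(u')$ is within $2\kappa$ of a single term, coming from a frequency that maximises $|c_{u'}|$ on $I$. This frequency does not depend on $i$.

For $u'=u$ it must be $\xi$, because $|c_u(\xi)|>\kappa$. So $|S_i(u)|\geq\eta-2\kappa$. Both points are typical, so $|S_i(u_0)|\geq\eta-4\kappa$. The maximiser $\xi_0$ for $u_0$ therefore satisfies
\[
|c_{u_0}(\xi_0)|\,|E((\xi_0-\xi)v_i)|\geq\eta-6\kappa\geq\eta/3\qquad\text{for all }i\in[t].
\]
Both factors are at most $1$, and $J\geq32r/\eta$. This gives (\ref{match}) and proves the claim.

\medskip
\noindent\textbf{Step 5: multi-affine structure.}
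Colour each surviving pair in $B$ by a frequency $\xi_0$ as in (\ref{match}). At most $3/\eta$ colours are used. Consider an axis-parallel line of $B'$, of length $L$. Sort the surviving pairs above it by their colour and by their piece in that direction. There are at most $3K/\eta^2$ classes.

Each class is the graph of a Freiman $r$-homomorphism. Indeed, take $2r$ of its pairs with $\sum y_l=\sum y_l'$, and put $\zeta=\sum\xi_l-\sum\xi_l'$. Then $\zeta\in Z_A$ for the piece $A$ in question, and $\|\zeta v_i/N\|\leq1/8$ for all $i\in[t]$ by (\ref{match}). Since $A$ is separated, $\zeta=0$.

Delete the classes with fewer than $\sigma L$ elements. Over all directions this costs at most $(s-1)\eta$. Parametrise $B$ by a product of intervals. By Lemma \ref{freiman}, what remains above each line is covered by $3KH/\eta^2=\eta^{-O(1)}$ affine maps. By Lemma \ref{interpolate}, after a further deletion of cost at most $\eta$, all surviving pairs in $B$ are covered by $\eta^{-2^{O(s)}}$ maps $\mu$ that are multi-affine in the parameters. The total cost of all our deletions is at most $3s\eta$.

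\medskip
\noindent\textbf{Step 6: removing the phases.}
Modulo $1$, each $\mu(u)v/N$ is a real multi-affine polynomial in $s$ of the parameters of $B$. Over all choices of $\Phi$ and $v$ there are at most $Rs\eta^{-2^{O(s)}}$ such polynomials. Take $M_1=M^{T'}$, where $T'=(R/\eps)^{2^{O(s)}}$ is the exponent that Lemma \ref{polyflat} requires for this many polynomials. That lemma partitions $B$ into $M$-boxes on which each of them varies by at most $1/M\leq\eta$ modulo $1$. We do this in every cell.

For $x$ and $x'$ as in (\ref{goal}), the same frequencies survive, with the same coefficients. Each phase $e_N(\xi v)$ changes by at most $2\pi\eta$. Therefore
\[
\E|\Phi(x)-\Phi(x')|\leq2(\sqrt\eta+3s\eta)+2\pi\eta\leq\eps/s,
\]
which is (\ref{goal}). The bound on the diameters is inherited from Step 3.

We have shown that one may take
\[
T_s(R,\eps)\leq(R/\eps)^{2^{O(s)}}\,T_{s-1}(R/\eps',\eps'),\qquad\text{where }\eps'\geq(\eps/s)^{O(1)}.
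\]
On iterating this, every accuracy that occurs is at least $\eps^{2^{O(s)}}$, and the number of functions is always at most $R\eps^{-2^{O(s)}}$. Multiplying the $s$ factors gives $T_s(R,\eps)\leq(R/\eps)^{2^{O(s)}}$.
\end{proof}

\section{The counting lemma}\label{app_count}

For $x\in\ZZ_{N'}^k$ put $L_j(x)=\sum_i(j-i)x_i$ and $\nu_j=\nu\circ L_j$. The form $L_j$ does not involve $x_j$, and if $x$ is uniform then $(L_1(x),\dots,L_k(x))$ is a uniformly random progression.

We quote the strong linear forms lemma of \cite{CFZ} in the explicit form given in \cite[Lemma C.1]{RW}. Suppose that $\nu$ satisfies the $(k,\lambda)$-linear forms condition with $\lambda\leq1$. Fix $j$, and let $x'$ be obtained from $x$ by resampling $x_j$. For $i\neq j$ let $0\leq g_i\leq\nu_i$ and $0\leq\widetilde g_i\leq1$ be functions that do not depend on $x_i$, and let $h_i,h_i'\in\{g_i,\widetilde g_i\}$. Then
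\begin{equation}\label{strong}
\Big|\E\,(\nu_j(x)-1)\prod_{i\neq j}h_i(x)h_i'(x')\Big|\leq4\lambda^{2^{1-k}}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{counting}]
We use the densification method of \cite{CFZ}. Fix $a\in[k]$ and put $h=(f-g)\circ L_a$. For $J\subseteq[k]\setminus\{a\}$ let
\[
\Delta(J):=\sup\Big|\E\,h\prod_{i\neq a}u_i\Big|.
\]
The supremum is over functions $u_i$ that do not depend on $x_i$, with $0\leq u_i\leq\nu_i$ for $i\in J$ and $0\leq u_i\leq1$ otherwise. Fixing $x_a$ and rescaling the other variables shows that $\Delta(\emptyset)\leq\eps$.

Now let $j\in J$, and put
\[
U:=\E_{x_j}h\prod_{i\neq a,j}u_i,\qquad U^*:=\E_{x_j}(\nu_a+1)\prod_{i\in J\setminus\{j\}}\nu_i.
\]
Then $|U|\leq U^*$, and the linear forms condition gives $\E(U^*-2)^2\ll\lambda$. Let $\widetilde U$ be the truncation of $U$ to $[-2,2]$, so that $\E(U-\widetilde U)^2\ll\lambda$. Splitting $\widetilde U$ into its positive and negative parts, we obtain
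\[
\E U^2=\E U\widetilde U+O(\lambda^{1/2})\leq4\Delta(J\setminus\{j\})+O(\lambda^{1/2}).
\]
Also, $\E(\nu_j-1)U^2$ is a signed sum of four averages of the form (\ref{strong}). By the Cauchy--Schwarz inequality $|\E u_jU|^2\leq2\,\E\nu_jU^2$, and hence
\[
\Delta(J)^2\ll\Delta(J\setminus\{j\})+\lambda^{2^{1-k}}.
\]
By induction $\Delta(J)\ll(\eps+\lambda^{2^{-k}})^{2^{-|J|}}$. The constant stays bounded because each step takes a square root. Finally, $\Lambda(f)-\Lambda(g)$ telescopes into $k$ terms, each bounded by some $\Delta(J)$.
\end{proof}

\end{document}
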